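\documentclass[12pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{convention}[theorem]{Convention}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Opp}{Opp}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\diam}{diam}
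\numberwithin{equation}{section}

\begin{document}

\title[RGD-systems of hyperbolic type and quasi-isometries]{RGD-systems of hyperbolic type and quasi-isometric rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry between twin building lattices of hyperbolic type is at bounded distance from an isomorphism of their twin buildings. It follows that these groups are quasi-isometrically rigid, and we classify them up to quasi-isometry. The result covers the $2$-spherical hyperbolic Kac--Moody groups, such as $E_{10}$, over all sufficiently large finite fields. It also covers the RGD-systems of type $(4,4,4)$ over $\FF_2$, which turn out to give uncountably many quasi-isometry classes.
\end{abstract}

\maketitle

\section{Introduction}

RGD-systems go back to Tits \cite{Ti92}, who used them to axiomatize the root groups of a Kac--Moody group. The group $G$ of an RGD-system $(G,(U_\alpha)_{\alpha\in\Phi})$ of type $(W,S)$ acts on a \emph{twin building} $\Delta=(\Delta_+,\Delta_-,\delta_*)$, that is, on two buildings which are tied together by a codistance. For $w\in W$ let $U_w$ be generated by the $U_\alpha$ with $1_W\in\alpha$ and $w\notin\alpha$. We call $G$ a \emph{twin building lattice} if the root groups and $H:=\bigcap_\alpha N_G(U_\alpha)$ are finite and
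\begin{equation}\label{eq:lattice}
\sum\nolimits_{w\in W}|U_w|^{-1}<\infty .
\end{equation}
The series converges, for instance, if all root groups have at least $|S|$ elements. Such a group is finitely generated and, modulo a finite kernel, it is a lattice in $\Aut(\Delta_+)\times\Aut(\Delta_-)$ (cf.\ \cite{Re99, CG03}). In affine type one obtains arithmetic groups like $\mathrm{SL}_3(\FF_q[t,t^{-1}])$. In irreducible non-affine type one typically obtains virtually simple groups \cite{CR09}.

A guiding question of the subject is how much of the rigidity of arithmetic groups survives for these non-linear lattices. Quasi-isometric rigidity of non-uniform arithmetic lattices was established by Schwartz \cite{Sc95}, Farb--Schwartz \cite{FS96}, Eskin \cite{Es98}, Dru\c{t}u \cite{Dr00}, Wortman \cite{Wo07} and others. For twin building lattices, Caprace and R\'emy \cite{CR10} proved that $G$ is undistorted in $\Delta_+\times\Delta_-$. By varying the type they obtained infinitely many quasi-isometry classes of finitely presented simple groups. This leaves open which groups are quasi-isometric to a given $G$, and whether lattices of the same type can be told apart. There are many such lattices. R\'emy \cite{Re02} found non-isomorphic Kac--Moody groups with the same buildings, and Bischof \cite{Bi25b}, starting from the tree products of \cite{Bi25a}, constructed uncountably many RGD-systems of type $(4,4,4)$ over $\FF_2$.

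We answer both questions when $W$ is a hyperbolic reflection group. We say that $(W,S)$ is \emph{hyperbolic} if $S$ is the set of reflections in the facets of a Coxeter polytope $\Pi\subseteq\HH^n$ of finite volume, where either $n\geq3$, or $n=2$ and $\Pi$ is compact. This includes all Fuchsian types, such as $(4,4,4)$. It also includes the Weyl group of every $2$-spherical generalized Cartan matrix of hyperbolic type, such as $E_{10}$.

An \emph{isomorphism} of twin buildings is allowed to exchange the two halves, and to transform distances and codistances by an isomorphism of the Coxeter systems. The group $\Aut(\Delta)$ is understood in this sense. It acts on the set $\Opp(\Delta)\subseteq\Delta_+\times\Delta_-$ of pairs of opposite chambers, which carries the sum $d$ of the two gallery metrics. Our main result is the following (cf.\ Theorem~\ref{thm:main}).

\begin{thmintro}\label{thm:A}
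Let $G$ and $G'$ be twin building lattices of hyperbolic types with twin buildings $\Delta$ and $\Delta'$, and let $o\in\Opp(\Delta)$, $o'\in\Opp(\Delta')$. For every quasi-isometry $\phi:G\to G'$ there is a unique isomorphism $f:\Delta\to\Delta'$ such that
\[ \sup_{g\in G} d\bigl(\phi(g)o',f(go)\bigr)<\infty . \]
The supremum is bounded in terms of $G$, $G'$, $o$, $o'$ and the quasi-isometry constants.
\end{thmintro}

\begin{rkintro}
Theorem~\ref{thm:A} fails in affine type, where the commensurator provides further quasi-isometries. We make no claim about twin trees, about non-compact polygons, or about Weyl groups which are not lattices in $\mathrm{Isom}(\HH^n)$.
\end{rkintro}

\begin{rkintro}
Bourdon--Pajot \cite{BP00} and Xie \cite{Xi06} proved rigidity of quasi-isometries of a single Fuchsian building which admits a uniform lattice. We do not use these results, and we know of no analogue for compact $\Pi$ and $n\geq3$. In our proof the rigidity of each half comes from the twinning.
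\end{rkintro}

\subsection*{Applications}

Let $\Gamma(G)$ be the image of $G^\dagger:=\langle U_\alpha\mid\alpha\in\Phi\rangle$ in $\Aut(\Delta)$. It is isomorphic to $G^\dagger/Z(G^\dagger)$ (cf.\ \cite[Section 8.8]{AB08}).

\begin{corintro}\label{cor:B}
For twin building lattices $G,G'$ of hyperbolic types the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $G$ and $G'$ are quasi-isometric;
\item their twin buildings are isomorphic;
\item $\Gamma(G)\cong\Gamma(G')$.
\end{enumerate}
\end{corintro}

In particular, the word metric of a split Kac--Moody lattice of hyperbolic type determines its Coxeter diagram and its ground field.

\begin{corintro}\label{cor:C}
Let $G$ be a twin building lattice of hyperbolic type.
\begin{enumerate}[label=(\alph*)]
\item The quasi-isometry group $\QI(G)$ is isomorphic to $\Aut(\Delta)$, and $\Gamma(G)$ has finite index in it.
\item Every finitely generated group quasi-isometric to $G$ maps with finite kernel onto a subgroup of finite index of $\Aut(\Delta)$.
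\item If $\Gamma(G)$ is simple, then it is, up to isomorphism, the only finitely generated simple group quasi-isometric to $G$.
\end{enumerate}
\end{corintro}

For a $2$-spherical hyperbolic Kac--Moody group $G$ over a large finite field, $\Gamma(G)$ is simple, finitely presented and has Property (T) by \cite{CR09, AM97, DJ02}. For simple \emph{uniform} lattices on Euclidean buildings a rigidity statement of this kind follows from \cite{KL97}; see \cite{TW25}.

\begin{corintro}\label{cor:D}
The twin building lattices of type $(4,4,4)$ over $\FF_2$ fall into uncountably many quasi-isometry classes.
\end{corintro}

The buildings $\Delta_\pm$ of all these groups are isomorphic (see the introduction of \cite{Bi25b}). Thus Corollary~\ref{cor:D} concerns lattices in a single locally compact group.

\subsection*{Overview}

Section~\ref{sec:prelim} collects notation and elementary lemmas. In Section~\ref{sec:split} we show that a quasi-isometry of $\Opp(\Delta)$ splits as a product. We use random flats which stay sublinearly close to the lattice, an idea of \cite{Es98, Dr00}, and the topology of asymptotic cones as in \cite{KL97, KKL98}. In Section~\ref{sec:apartments} we expand top-dimensional cycles in terms of twin apartments. This shows that both factors preserve apartments, and then that they are close to isomorphisms. In Section~\ref{sec:twinning} we prove that a twinning of hyperbolic type admits no bounded perturbation, and deduce Theorem~\ref{thm:A}. The corollaries are proved in Section~\ref{sec:applications}.

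\section{Preliminaries}\label{sec:prelim}

Our reference for buildings is \cite{AB08}. We regard a building as its set of chambers, with Weyl distance $\delta$ and gallery metric $d$. An isomorphism of buildings may transform $\delta$ by an isomorphism of Coxeter systems. We write $B_\rho(\cdot)$ and $N_\rho(\cdot)$ for closed balls and neighbourhoods, and $z+z'$ for the symmetric difference of two sets.

\begin{convention}
Throughout, $G$ is a twin building lattice of hyperbolic type $(W,S)$ with twin building $\Delta$, and $\epsilon\in\{+,-\}$. Objects attached to a second such group $G'$ carry a prime. We put $r:=1$ if $\Pi$ is compact, and $r:=n-1\geq2$ otherwise.
\end{convention}

\subsection*{Coxeter systems}

We identify $w\in W$ with the tile $w\Pi$, roots with half-spaces and walls with hyperplanes. The reflection in a wall $M$ is denoted by $\sigma_M$. Convex sets of chambers are the intersections of roots.

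If $\Pi$ is not compact, we fix a $W$-invariant family of open horoballs with disjoint closures, centred at the ideal vertices of the tiles, each meeting only the walls through its centre. Removing them turns $\Pi$ into a compact cell $\Pi^0$. If $\Pi$ is compact, we put $\Pi^0:=\Pi$. Convergence of chambers or panels to a point of $\partial\HH^n$ refers to these truncated cells.

Every point of $\partial\HH^n$ is a limit of chambers. For a wall $M$, every point of $\partial M$ is a limit of panels of $M$, because no half-space of $M$ lies in one of the horoballs. The limit set of a root is a closed round disc. Hence distinct roots are at infinite Hausdorff distance, and an automorphism of the Coxeter building with bounded displacement is trivial. If $n=2$, distinct walls have no common endpoint, since $W$ contains no parabolic isometry.

\subsection*{Buildings}

An \emph{apartment} of $\Delta_\epsilon$ is the image of any $\delta$-isometric embedding of $W$. Realizing each chamber as a copy of $\Pi$ gives a $\mathrm{CAT}(-1)$ space $X_\epsilon$ in which apartments are convex copies of $\HH^n$ (cf.\ \cite[Section 12.2]{AB08}). An apartment is the union of the geodesics joining its limit points. So an apartment which lies in a bounded neighbourhood of another one is equal to it.

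The ideal vertices of $\Pi$ correspond to subsets $J\subseteq S$ for which $\langle J\rangle$ is a cocompact reflection group of $\RR^r$. Residues of these types are called \emph{cusp residues}. Let $X^0_\epsilon\subseteq X_\epsilon$ be the union of the truncated chambers. It is a deformation retract of $X_\epsilon$, hence a contractible, locally finite cell complex of dimension $n$. The faces created by the truncation form a subcomplex $\partial X^0_\epsilon$, whose components are the Euclidean realizations of the cusp residues.

Two distinct ideal vertices have finite common stabilizer. Therefore the projection of a cusp residue $\tilde R$ onto a different cusp residue $R$ is a spherical residue. Every chamber of $N_\rho(R)\cap N_\rho(\tilde R)$ is within $3\rho$ of this projection. So there is a constant $C_0$ with
\begin{equation}\label{eq:isolated}
\diam\bigl(N_\rho(R)\cap N_\rho(\tilde R)\bigr)\leq6\rho+C_0\qquad\text{for all }\rho\geq0 .
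\end{equation}

We need the following facts about an asymptotic cone $T$ of $\Delta_\epsilon$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} If $r=1$, then $\Delta_\epsilon$ is Gromov hyperbolic and $T$ is an $\RR$-tree.
\item\label{C2} If $r\geq2$, every path-connected subset of $T$ without a cut point lies in the limit of a sequence of cusp residues. Indeed, attaching combinatorial horoballs to the cusp residues gives a space quasi-isometric to $X_\epsilon$. By \cite[Theorem 1.1]{Si12} the cone is tree-graded with respect to the limits of cusp residues (see also \cite{Ca09}), and \cite[Lemma 2.15]{DS05} applies.
\item\label{C3} Compact subsets of $T$ have covering dimension at most $r$. For $r\geq2$ this follows from \cite[Theorem C]{Kl99}, which bounds this dimension by that of the flats of the Davis realization. Flats of dimension at least $2$ lie near cusp residues \cite{DS05, Ca09}.
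\end{enumerate}

\subsection*{Twin buildings}

For chambers of different signs we also write $\delta$ for $\delta_*$. We put $h(x,y):=\ell(\delta_*(x,y))$ and $\Opp:=\Opp(\Delta)$. Then $h$ is the distance to $\Opp$ in $\Delta_+\times\Delta_-$. The set $y^{\mathrm{op}}$ of chambers opposite to $y$ is infinite.

We recall from \cite[Section 5.8]{AB08} that a pair of apartments $A=(A_+,A_-)$ is a \emph{twin apartment} if each of its chambers $y$ has exactly one opposite $\bar y$ in $A$. In that case $y\mapsto\bar y$ preserves $\delta$, and $\delta_*(y,x)=\delta(\bar y,x)$ for $x,y\in A$ of different signs. Any two chambers lie in a twin apartment, and opposite chambers $c,y$ lie in a unique one, denoted by $A(c,y)$.

Let $P$ be an $s$-panel and let $a$ be a chamber of either sign. Then $\delta(a,\cdot)$ takes two values $w,ws$ on $P$. The chamber $\proj_Pa$ is the unique one with the shorter value if $a$ and $P$ have the same sign, and the unique one with the longer value otherwise. We define
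\[ m(a,P):=\ell(wsw^{-1}). \]
If $a$ lies in an apartment in which $P$ is a panel of the wall $M$, then $m(a,P)=d(a,\sigma_Ma)$.

\begin{lemma}\label{lem:proj}
Let $P$ be a panel and let $a,a'$ be chambers of the same sign.
\begin{enumerate}[label=(\alph*)]
\item We have $|m(a,P)-m(a',P)|\leq2d(a,a')$.
\item If $a,a'$ lie in a panel $Q$ and $\proj_Pa\neq\proj_Pa'$, then $m(a,P)=1$ and $m(x,Q)=1$ for all $x\in P$.
\item If $m(a,P)>2d(a,a')$, then $\proj_Pa=\proj_Pa'$.
\item If $c,y$ are opposite and $P$ meets $A(c,y)$, then $P\cap A(c,y)=\{\proj_Pc,\proj_Py\}$ and $m(c,P)=m(y,P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be of type $s$, let $a,a'$ be $t$-adjacent, let $x\in P$ and put $w:=\delta(a,x)$. Then $\delta(a',x)\in\{w,tw\}$, which gives (a). The sign of $\ell(ws)-\ell(w)$ decides whether $x$ is the projection. This sign is the same for $w$ and $tw$ unless $tw=ws$, and the last condition does not depend on $x$. This gives (b), and (c) follows from (a) and (b). Assertion (d) holds because $\delta(c,\cdot)=\delta(y,\cdot)$ on $A(c,y)$.
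\end{proof}

\subsection*{Root group data}

We use the standard properties of the action of $G$ on $\Delta$ from \cite[Chapter 8]{AB08}. The group $G$ is transitive on $\Opp$ with stabilizers conjugate to $H$, and it is Weyl transitive on each half. Panels of type $s$ have $q_s+1$ chambers, where $q_s=|U_{\alpha_s}|$, and $q_w:=|U_w|$ is the product of the $q_s$ along a reduced word for $w$. For $x\in\Delta_\epsilon$ let $K_x$ be the stabilizer of $x$ in the closure of the image of $G$ in $\Aut(\Delta_\epsilon)$. It is a compact open subgroup of that closure.

\begin{lemma}[{\cite{CR10}}]\label{lem:undistorted}
The orbit maps $G\to\Opp$ are quasi-isometries.
\end{lemma}
\begin{proof}
Join two elements of $\Opp$ if their distance is at most $2$. By the \v{S}varc--Milnor lemma it suffices to connect $(x,y)$ to $(x',y')$ by a path of linear length. Moving $y$ along a gallery, and $x$ by at most one step each time, we reduce to the case $y=y'$. Let $x_1$ be $s$-adjacent to $x$ and closer to $x'$. By thickness the $s$-panel of $y$ contains a chamber $y_1$ opposite to both $x_1$ and $x'$. We pass to $(x_1,y_1)$ and $(x',y_1)$ and use induction.
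\end{proof}

We call two apartments $\Sigma,\tilde\Sigma$ of $\Delta_\epsilon$ \emph{adjacent} if $\Sigma+\tilde\Sigma$ is an apartment. Sets of chambers carry the topology of pointwise convergence.

\begin{lemma}\label{lem:apartments}
The following hold in $\Delta_\epsilon$.
\begin{enumerate}[label=(\alph*)]
\item Every apartment is a limit of halves of twin apartments.
\item Every root of an apartment $\Sigma$ has the form $\Sigma\cap\tilde\Sigma$ with $\tilde\Sigma$ adjacent to $\Sigma$.
\item If $\Sigma,\tilde\Sigma$ are adjacent, then $\Sigma\cap\tilde\Sigma$ is a root of both, and $N_\rho(\Sigma)\cap N_\rho(\tilde\Sigma)\subseteq N_{3\rho}(\Sigma\cap\tilde\Sigma)$.
\item Two halves of twin apartments containing a chamber $c$ are joined by a finite chain of such halves, all containing $c$, in which consecutive members are adjacent.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\Sigma$ be an apartment and let $A$ be a twin apartment with $c\in\Sigma\cap A_\epsilon$. Let $x\in\Sigma\setminus A_\epsilon$ be closest to $c$, and let $P$ be a panel containing $x$ and a chamber $x'\in\Sigma\cap A_\epsilon$. By convexity $\Sigma\cap A_\epsilon$ lies in the root of $A_\epsilon$ which contains $x'$ and has $P$ on its wall. The corresponding root group fixes this root and is transitive on $P\setminus\{x'\}$. So some translate of $A_\epsilon$ contains $\Sigma\cap A_\epsilon$ and $x$. Now iterate.

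(b) By (a) and the compactness of $K_c$ we may assume that $\Sigma$ is half of a twin apartment. Let $u\neq1$ be in the root group fixing the root $\alpha$. There are $u',u''$ in the root group fixing $-\alpha$ such that $u'uu''$ interchanges $\alpha$ and $-\alpha$. Hence $u'^{-1}\alpha=u(-\alpha)$. We have $\Sigma\cap u\Sigma=\alpha$, and $\Sigma+u\Sigma=(-\alpha)\cup u(-\alpha)=u'^{-1}\Sigma$.

(c) The sets $\Sigma\cap\tilde\Sigma$ and $\Sigma\cap(\Sigma+\tilde\Sigma)$ are convex and partition $\Sigma$. They are non-empty, as no apartment properly contains another one. So they are opposite roots. A minimal gallery from $\Sigma\setminus\tilde\Sigma$ to $\tilde\Sigma\setminus\Sigma$ lies in $\Sigma+\tilde\Sigma$. The panel at which it leaves $\Sigma$ contains a second chamber of $\Sigma$, which must lie in $\Sigma\cap\tilde\Sigma$. This gives the inclusion.

(d) Let $\Sigma$ be one such half. The others are of the form $u_1\cdots u_k\Sigma$, where the $u_i\neq1$ lie in root groups of roots of $\Sigma$ containing $c$. By the proof of (b), the apartments $u_1\cdots u_i\Sigma$ form the required chain.
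\end{proof}

\section{Quasi-isometries split as products}\label{sec:split}

\begin{convention}\label{conv:phi}
In this section and the next, $\phi:\Opp\to\Opp'$ is a quasi-isometry with quasi-inverse $\psi$, and all their constants are at most $L$. A bound is \emph{uniform} if it depends only on $L$, $G$ and $G'$. We extend $\phi$ to $\Delta_+\times\Delta_-$ by precomposing it with a nearest point map to $\Opp$, and denote its two coordinates by $\phi^+$ and $\phi^-$. We do the same for $\psi$.
\end{convention}

The extended map satisfies the quasi-isometry inequalities at $p,\tilde p$ with an extra error $L(h(p)+h(\tilde p))$. Consider a non-principal ultrafilter $\omega$, scales $\lambda_j\to\infty$, base points with bounded $h$, and maps $\phi_j$ as in Convention~\ref{conv:phi}. Let $T_+\times T_-$ be the resulting cone of $\Delta_+\times\Delta_-$, and let $Y$ be the zero set of $\lim_\omega h/\lambda_j$ in it. The $\phi_j$ induce an $L$-bi-Lipschitz embedding
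\[ \phi_\omega:Y\to T'_+\times T'_- . \]
We allow $\phi_j$ to vary with $j$ so that arguments by contradiction yield uniform bounds.

\subsection*{Tame sets}

For $(x,y)\in\Delta_+\times\Delta_-$, a \emph{random copy at $(x,y)$} of a set or of a point is its image under a Haar-random element of $K_x\times K_y$. A set $Z\subseteq\Delta_+\times\Delta_-$ is \emph{$N$-tame at $p_0$} if
\[ h(p)\leq N+\sqrt{d(p,p_0)}\qquad\text{for all }p\in Z . \]
It is \emph{tame} if this holds for some $N$ and $p_0$. If $Z_j$ is $N_j$-tame at the $j$-th base point and $\lim_\omega N_j/\lambda_j=0$, then the limit of the $Z_j$ lies in $Y$.

\begin{lemma}\label{lem:random}
There are $C,\kappa>0$ such that the following hold for all $p_0\in\Delta_+\times\Delta_-$.
\begin{enumerate}[label=(\alph*)]
\item A random copy $p$ at $p_0$ of any point satisfies $h(p)\geq N$ with probability at most $C^{1+h(p_0)}e^{-\kappa N}$.
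\item If $|Z\cap B_t(p_0)|\leq E(1+t)^E$ for all $t$, then a random copy of $Z$ at $p_0$ fails to be $N$-tame at $p_0$ with probability at most $C_E\,C^{h(p_0)}e^{-\kappa N}$, where $C_E$ depends only on $E$ and $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The point $p$ is uniformly distributed on a product of two Weyl spheres. So it arises from $p_0$ by finitely many steps, each of which replaces one of the two chambers by a uniformly chosen $s$-adjacent chamber, for a prescribed $s$. Consider a step of the second chamber, and let $\ell(ws)>\ell(w)$. The codistance passes from $w$ to $ws$ with probability $1/q_s$ and stays at $w$ otherwise. It passes from $ws$ to $w$ with probability $1$. Hence the step preserves the measure $\pi(w):=1/q_w$ on $W$. The same is true for a step of the first chamber. The initial law of the codistance is at most $q_{\delta_*(p_0)}\pi$, and therefore so is the final law.

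The series $\sum_wt^{\ell(w)}/q_w$ is a rational function of $t$ (cf.\ \cite[Chapter 17]{Da08}). By \eqref{eq:lattice} it is bounded on the open unit disc, so its radius of convergence exceeds $1$. Thus $\pi$ has exponential tails, which proves (a). Assertion (b) follows by summing over $Z$.
\end{proof}

If $r=1$, we fix three geodesic rays in $W$ from $1_W$ to three distinct boundary points. A \emph{tripod} with \emph{centre} $y$ is their image under a $\delta$-isometric embedding $W\to\Delta_\epsilon$ with $1_W\mapsto y$. If $r\geq2$, a \emph{flat} is a set $F_+\times F_-$, where $F_\epsilon$ is an apartment of a cusp residue of $\Delta_\epsilon$. Lemma~\ref{lem:random}(b) applies to products of tripods and to flats.

\begin{lemma}\label{lem:rank}
We have $r=r'$.
\end{lemma}
\begin{proof}
A tame product of two tripods, or a tame flat, gives a $2r$-cell in $Y$. It embeds in $T'_+\times T'_-$, so $r\leq r'$ by \ref{C3}. The claim follows by symmetry.
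\end{proof}

\subsection*{The compact case}

In this subsection $r=1$. In a product of two $\RR$-trees, a set is \emph{horizontal} if its second coordinate is constant, and \emph{vertical} if its first coordinate is constant. A \emph{rectangle} is a product of two non-degenerate segments, and a \emph{quadrant at $p$} is a rectangle with corner $p$. The next lemma is a special case of results in \cite[Section 6]{KL97}.

\begin{lemma}\label{lem:disc}
Let $\DD$ be a closed topological disc in a product of two $\RR$-trees and let $p\in\DD\setminus\partial\DD$. Near $p$, the disc $\DD$ coincides with a finite union of quadrants at $p$.
\end{lemma}
\begin{proof}
The two projections of $\DD$ are compact trees. Their product $Z$ is contractible and has dimension at most $2$. Choose $\eta$-dense finite subtrees $Z_1,Z_2$ of the projections, where $10\eta<d(p,\partial\DD)$. Slide $\partial\DD$ along geodesics into $Z_1\times Z_2$ and contract it there. The image $\DD'$ of this null-homotopy lies in $N_{2\eta}(\partial\DD)\cup(Z_1\times Z_2)$.

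Suppose that $\DD\not\subseteq\DD'$. Collapsing the complement of a small open disc in $\DD\setminus\DD'$ gives a map $\DD\cup\DD'\to\mathbb S^2$. It has degree $\pm1$ on the singular sphere formed by $\DD$ and the null-homotopy. As $\dim Z\leq2$, it extends to $Z$ (cf.\ \cite[Theorem VI.4]{HW41}), which contradicts the contractibility of $Z$.

So near $p$ the disc lies in the finite square complex $Z_1\times Z_2$, in which we may take $p$ to be a vertex. By invariance of domain, each open square at $p$ is, near $p$, contained in $\DD$ or disjoint from $\DD$. No open subset of $\DD$ lies in the $1$-skeleton, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:slices}
Every horizontal or vertical segment of $Y$ lies in a rectangle contained in $Y$. On such a rectangle, $\phi_\omega$ either maps horizontal segments to horizontal ones and vertical segments to vertical ones, or it interchanges the two kinds.
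\end{lemma}
\begin{proof}
Let $I\times\{b\}\subseteq Y$ be a segment. We claim that $I\times\tau\subseteq Y$ for a union $\tau$ of three rays which issue from $b$ in distinct directions. Write $I$ as a limit of minimal galleries $I_j$ of length $O(\lambda_j)$, and $b$ as a limit of chambers $b_j$. The maximum $h_j$ of $h$ on $I_j\times\{b_j\}$ satisfies $\lim_\omega h_j/\lambda_j=0$. By Lemma~\ref{lem:random}(b), summed over $x\in I_j$, there are $N_j=O(h_j+\log\lambda_j)$ and a tripod $\tau_j$ with centre $b_j$ such that $\{x\}\times\tau_j$ is $N_j$-tame at $(x,b_j)$ for all $x\in I_j$. The limit of the $\tau_j$ is as required. The same holds for vertical segments, and the first assertion follows.

Let $I\times J\subseteq Y$ be a rectangle with image $\DD$. By Lemma~\ref{lem:disc}, near an interior point $\DD$ is a cyclic union of quadrants. Call the point \emph{regular} if their number is four. The same local description shows that the non-regular points form a closed discrete subset of the interior of $\DD$.

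Let $p=(a,b)$ be an interior point of $I\times J$. By the claim there is a segment $J'$ with $J'\cap J=\{b\}$ and $I\times J'\subseteq Y$. So $I\times\{b\}$ is the intersection of three rectangles in $Y$ having $p$ as an interior point. Applying Lemma~\ref{lem:disc} to their images, we see that near $\phi_\omega(p)$ the arc $\phi_\omega(I\times\{b\})$ consists of two segments issuing from $\phi_\omega(p)$, each horizontal or vertical. The same is true for $\phi_\omega(\{a\}\times J)$.

Suppose that $\phi_\omega(p)$ is regular. Then $\DD$ contains only four such germs of segments, and $\phi_\omega$ respects their cyclic order. So near $p$ one of the two segments through $p$ has horizontal image and the other has vertical image. Which of the two alternatives occurs is locally constant along both segments. Any two interior points with regular image are joined by a path of horizontal and vertical segments consisting of such points. Hence the alternative is the same at all of them, and the second assertion follows by continuity.
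\end{proof}

\begin{lemma}\label{lem:compact}
After possibly exchanging the halves of $\Delta'$, the sets $\phi^+(\{x\}\times x^{\mathrm{op}})$ and $\phi^-(y^{\mathrm{op}}\times\{y\})$ have uniformly bounded diameter for all $x\in\Delta_+$ and $y\in\Delta_-$.
\end{lemma}
\begin{proof}
Let $\tau$ be a tripod with centre $y$ and legs $\tau_1,\tau_2,\tau_3$, such that $\{x\}\times\tau$ is $N$-tame at $(x,y)$. For a sign $\epsilon$ put $o:=\phi^\epsilon(x,y)$ and $p^i_k:=\phi^\epsilon(x,\tau_i(2^k))$. We claim that there is $k_0$, uniform for given $N$, such that for each $k\geq k_0$ some sign $\epsilon$ satisfies
\begin{gather*}
(p^i_k\mid p^i_{k+1})_o\geq\frac{2^k}{2L},\qquad (p^i_k\mid p^l_k)_o\leq\frac{2^k}{8L},\\
d\bigl(\phi^{-\epsilon}(x,y),\phi^{-\epsilon}(x,\tau_i(2^k))\bigr)\leq\frac{2^k}{8L}
\end{gather*}
for all $i\neq l$. Here $(\cdot\mid\cdot)_o$ is the Gromov product. Otherwise take counterexamples with $k_j\to\infty$ and put $\lambda_j:=2^{k_j}$. The limit is a vertical union of three rays in $Y$. By Lemma~\ref{lem:slices} each of its segments has horizontal or vertical image, and overlapping segments behave alike. So one coordinate of $\phi_\omega$ is constant on it, and the other is an $L$-bi-Lipschitz embedding into an $\RR$-tree. This gives the three inequalities for $\omega$-almost all $j$, a contradiction.

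The first inequality for $k$ is incompatible with the third one for $k+1$ and the opposite sign. So $\epsilon$ does not depend on $k$, and we call it the \emph{sign} of $\{x\}\times\tau$. By hyperbolicity and the first inequality, $p^i_k$ converges to a boundary point $\xi_i$, and $(p^i_k\mid\xi_i)_o\geq2^k/(2L)-O(1)$. Using the second inequality for one large $k$, we get a bound on the products $(\xi_i\mid\xi_l)_o$ which is uniform for given $N$. Thus $\xi_1,\xi_2,\xi_3$ determine $o$ up to an error which is uniform for given $N$.

Now let $x,x'\in y^{\mathrm{op}}$. By Lemma~\ref{lem:random}(b) there are a uniform $N$ and a tripod $\tau$ with centre $y$ such that $\{x\}\times\tau$ and $\{x'\}\times\tau$ are $N$-tame at $(x,y)$ and $(x',y)$, respectively. The points $\phi(x,\tau_i(2^k))$ and $\phi(x',\tau_i(2^k))$ are at distance $o(2^k)$. So the two sets have the same sign $\epsilon$ and give the same points $\xi_i$. Hence $d(\phi^\epsilon(x,y),\phi^\epsilon(x',y))$ is uniformly bounded.

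It remains to compare signs. Form the cone with constant $\phi_j=\phi$, constant base point and $\lambda_j=2^j$. The legs of all tame sets $\{x\}\times\tau$ become vertical rays in $Y$ issuing from the base point. Two such rays overlap or form a line, so all these sets have the same sign by Lemma~\ref{lem:slices}. The whole discussion applies equally to the tame sets $\tau\times\{y\}$. Finally, a tame product of two tripods yields a quadrant in $Y$ at the base point. By Lemma~\ref{lem:slices} the two families have opposite signs.
\end{proof}

\subsection*{The non-compact case}

In this subsection $r\geq2$. A \emph{block} is a product $R_+\times R_-$ of two cusp residues.

\begin{lemma}\label{lem:flat}
Let $F$ be a flat which is $N$-tame at $p_0\in F$. There is a unique block $\Theta(F)$ of $\Delta'$ with $d(\phi(p),\Theta(F))=o(d(p,p_0))$ for $p\in F$. The distance $d(\phi(p_0),\Theta(F))$ is uniformly bounded for given $N$. If two tame flats contain a common product of two sectors, then they have the same block.
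\end{lemma}
\begin{proof}
For a sequence of such data with fixed $N$, the limit $F_\omega\subseteq Y$ is homeomorphic to $\RR^{2r}$. Consider one coordinate of $\phi_\omega$ on $F_\omega$. The other coordinate embeds each of its fibres in $T'_+$ or $T'_-$, so these fibres have dimension at most $r\leq2r-2$ by \ref{C3}. They therefore have no interior and do not separate $F_\omega$ (cf.\ \cite[Theorem IV.4]{HW41}). Hence the coordinate is non-constant on every open set, and its image has no cut point. By \ref{C2}, $\phi_\omega(F_\omega)$ lies in a limit of blocks.

Arguing by contradiction, we obtain $\mu>0$ and, for each $\eta>0$, a number $t_\eta$, all uniform for given $N$, with the following property. For $t\geq t_\eta$, both projections of $\phi(F\cap B_t(p_0))$ have diameter at least $\mu t$, and this set lies in the $\eta t$-neighbourhood of some block $\Theta_t$. Let $\eta<\mu/20$ and let $t$ be large. Then \eqref{eq:isolated} shows that $\Theta_t$ is unique, and that $\Theta_{t'}=\Theta_t$ for $t\leq t'\leq2t$. This gives the existence of $\Theta(F)$ and the bound.

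In the cone with constant data, the limit of a product of sectors has interior points in $F_\omega$, so neither coordinate of $\phi_\omega$ is constant on it. By \eqref{eq:isolated}, the limits of two distinct cusp residues share at most one point. This proves the uniqueness and the last assertion.
\end{proof}

\begin{lemma}\label{lem:block}
For every block $R$ of $\Delta$ there is a block $\Theta(R)$ of $\Delta'$ such that, for $p\in R$, the distance $d(\phi(p),\Theta(R))$ is uniformly bounded in terms of $h(p)$.
\end{lemma}
\begin{proof}
Let $p=(x,y)\in R=R_+\times R_-$ and let $F$ be a random copy at $p$ of a flat $F_+\times F_-\subseteq R$ containing $p$. By Lemma~\ref{lem:random}(b), $F$ is almost surely tame, and it is $N$-tame at $p$ with positive probability for some $N$ depending only on $h(p)$. By Lemma~\ref{lem:flat} it suffices to show that $\Theta(F)$ is almost surely equal to one block, which does not depend on $p$.

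Let $J$ be the type of $R_+$ and let $v\in\langle J\rangle$ be a translation parallel to no wall. Then $\ell(v^j)=|j|\ell(v)$ for $j\in\ZZ$. Let $a_j\in F_+$ be the chamber with $\delta(x,a_j)=v^j$. The convex hull of all $a_j$ is $F_+$, and the convex hulls of $(a_j)_{j\geq0}$ and of $(a_j)_{j\leq0}$ both contain a sector. Suppose that $\delta(x,b)=v^j$ and $\delta(x,b')=v^{-j}$. Then $\delta(b',b)=v^{2j}$, and $x$ is determined by $(b',b)$. By Weyl transitivity, $K_x$ is transitive on such pairs $(b',b)$. So, for random $k\in K_x$, the sequences $(ka_j)_{j\geq0}$ and $(ka_j)_{j\leq0}$ are independent, and their laws do not depend on $F_+$. The same applies to $F_-$.

Thus $F=F(\zeta_1,\zeta_2)$, where $\zeta_1$ consists of the two forward sequences, $\zeta_2$ consists of the two backward sequences, and $\zeta_1,\zeta_2$ are independent. Let $(\zeta_1',\zeta_2')$ be an independent sample. Almost surely the flats $F(\zeta_1,\zeta_2)$, $F(\zeta_1,\zeta_2')$ and $F(\zeta_1',\zeta_2')$ are tame, and consecutive ones share a product of sectors. So they have the same block, and $\Theta(F)$ is almost surely constant.

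Let $\tilde p\in R$ be another point, and start from a flat containing $p$ and $\tilde p$. The common stabilizer of $p$ and $\tilde p$ is open in the stabilizer of either point, so it has positive measure in both. Hence the two constants agree.
\end{proof}

\begin{lemma}\label{lem:noncompact}
After possibly exchanging the halves of $\Delta'$, we have $\Theta(R_+\times R_-)=\Theta_+(R_+)\times\Theta_-(R_-)$, where $\Theta_\epsilon$ is a bijection between the sets of cusp residues of $\Delta_\epsilon$ and $\Delta'_\epsilon$. Moreover, the conclusion of Lemma~\ref{lem:compact} holds.
\end{lemma}
\begin{proof}
Let $\Theta'$ be the map associated with $\psi$, and let $R$ be a block. By Lemma~\ref{lem:random}(a), for large $N$ both projections of $\{p\in R\mid h(p)\leq N\}$ are unbounded. By Lemma~\ref{lem:block}, applied to $\phi$ and then to $\psi$, this set lies in a bounded neighbourhood of $\Theta'\Theta(R)$. So $\Theta'\Theta(R)=R$ by \eqref{eq:isolated}. By symmetry $\Theta'=\Theta^{-1}$.

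Consider two blocks $R_+\times R_-$ and $R_+\times\tilde R_-$, and choose $y\in R_-$ and $\tilde y\in\tilde R_-$. By Lemma~\ref{lem:random}(a) there is an unbounded set of $a\in R_+$ on which $h(a,y)$, and hence $h(a,\tilde y)$, is bounded. The points $\phi(a,y)$ form an unbounded set at bounded distance from the images of both blocks. By \eqref{eq:isolated} these images have a common factor. So $\Theta$ and $\Theta^{-1}$ preserve the relation of having a common factor. The maximal sets of pairwise related blocks are the rows and the columns, and two distinct such sets are disjoint exactly if they are of the same kind. The first assertion follows.

Every $x\in\Delta_+$ is within distance $1$ of two distinct cusp residues $R_1,R_2$, and every $y\in x^{\mathrm{op}}$ lies in some cusp residue. By Lemma~\ref{lem:block}, $\phi^+(x,y)$ is uniformly close to both $\Theta_+(R_1)$ and $\Theta_+(R_2)$. Now \eqref{eq:isolated} bounds the diameter of $\phi^+(\{x\}\times x^{\mathrm{op}})$. The other sign is symmetric.
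\end{proof}

\subsection*{The splitting}

\begin{proposition}\label{prop:split}
After possibly exchanging the halves of $\Delta'$, there are quasi-isometries $\phi_\epsilon:\Delta_\epsilon\to\Delta'_\epsilon$ with quasi-inverses $\psi_\epsilon$ such that $\phi$ and $\psi$ are at bounded distance from $\phi_+\times\phi_-$ and $\psi_+\times\psi_-$ on $\Opp$ and $\Opp'$, respectively. The maps $\phi_\epsilon$ and $\psi_\epsilon$ send each cusp residue into a bounded neighbourhood of a cusp residue, and in this way induce mutually inverse bijections. All constants are uniform.
\end{proposition}
\begin{proof}
Put $\phi_+(x):=\phi^+(x,y)$ for some $y\in x^{\mathrm{op}}$, and define $\phi_-$ similarly. By Lemmas~\ref{lem:compact} and \ref{lem:noncompact} the choices matter only up to a uniform error. Two adjacent chambers lie in a twin apartment, where they have adjacent opposites. So $\phi_\epsilon$ is coarsely Lipschitz. The same construction applies to $\psi$. It does not exchange the halves, because $\psi\phi$ is close to the identity and the sets $y^{\mathrm{op}}$ are unbounded. Hence $\psi_\epsilon$ is a quasi-inverse of $\phi_\epsilon$. The statement on cusp residues follows from Lemmas~\ref{lem:block} and \ref{lem:noncompact}.
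\end{proof}

\section{Quasi-isometries and apartments}\label{sec:apartments}

In this section $\phi_\epsilon$ and $\psi_\epsilon$ are as in Proposition~\ref{prop:split}.

\subsection*{Cycles}

A \emph{cycle} of $\Delta_\epsilon$ is a set of chambers which meets every panel in an even number of chambers. The cycles form an $\FF_2$-vector space $Z(\Delta_\epsilon)$, which contains the apartments.

\begin{lemma}\label{lem:cycles}
Let $z\in Z(\Delta_\epsilon)$ and $y\in\Delta_{-\epsilon}$.
\begin{enumerate}[label=(\alph*)]
\item For all $c\in z$ and $w\in W$ there is $a\in z$ with $\delta(c,a)=w$.
\item If $z\cap y^{\mathrm{op}}$ is finite, then $z=\sum_{c\in z\cap y^{\mathrm{op}}}A(c,y)_\epsilon$.
\item Suppose that $z\cap y^{\mathrm{op}}\subseteq B_D(a)$ for some $a\in\Delta_\epsilon$, and let $P$ be a panel meeting $z$. Then $m(a,P)\leq m(y,P)+2D$. If $m(a,P)>2D$, then $z$ meets $P$ exactly in $\{\proj_Pa,\proj_Py\}$, and so does every summand in (b) which meets $P$.
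\end{enumerate}
\end{lemma}
\begin{proof}
A panel meeting $z$ contains at least two chambers of $z$. So $z$ contains a gallery of any given type starting at $c$, which proves (a).

The difference of the two sides in (b) is a cycle disjoint from $y^{\mathrm{op}}$. Suppose that it is not empty, and choose a chamber $x$ in it for which $w:=\delta_*(y,x)$ has minimal length. There is $s\in S$ with $\ell(ws)<\ell(w)$. The cycle contains a chamber $s$-adjacent to $x$, and this chamber has codistance $ws$ from $y$. This is a contradiction.

In (c) the panel $P$ meets some summand $A(c,y)_\epsilon$, and the inequality follows from Lemma~\ref{lem:proj}(a),(d). If $m(a,P)>2D$, then Lemma~\ref{lem:proj}(c),(d) show that each summand meets $P$ in $\emptyset$ or in $\{\proj_Pa,\proj_Py\}$. The same is then true for their sum.
\end{proof}

\begin{lemma}\label{lem:transport}
We have $n=n'$. There are mutually inverse continuous linear maps $\phi_*:Z(\Delta_\epsilon)\to Z(\Delta'_\epsilon)$ and $\psi_*:Z(\Delta'_\epsilon)\to Z(\Delta_\epsilon)$ such that $\phi_*z$ and $\psi_*z'$ are at uniformly bounded Hausdorff distance from $\phi_\epsilon(z)$ and $\psi_\epsilon(z')$, respectively.
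\end{lemma}
\begin{proof}
The $n$-cells of $X^0_\epsilon$ correspond to the chambers, and the $(n-1)$-cells outside $\partial X^0_\epsilon$ correspond to the panels. So $Z(\Delta_\epsilon)$ is the locally finite homology group $H^{\mathrm{lf}}_n(X^0_\epsilon,\partial X^0_\epsilon;\FF_2)$.

The complex $X^0_\epsilon$ and the components of $\partial X^0_\epsilon$ are contractible and cocompact, and there are finitely many orbits of components. So they are uniformly contractible: a cellular cycle of bounded diameter (reduced, in degree $0$) bounds within a bounded neighbourhood. The same holds for $\Delta'$. By Proposition~\ref{prop:split} and induction over the skeleta, we obtain cellular chain maps of pairs which send each cell to a chain uniformly close to its image under $\phi_\epsilon$ and $\psi_\epsilon$, respectively. In the same way we obtain chain homotopies of pairs, of uniformly bounded displacement, from both compositions to the identity.

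All these maps extend to locally finite chains, so they induce mutually inverse isomorphisms of $H^{\mathrm{lf}}_*$. Comparing the top non-vanishing degrees gives $n=n'$. In degree $n$ there are no boundaries, and we obtain $\phi_*$ and $\psi_*$. Each coefficient of $\phi_*z$ depends on finitely many coefficients of $z$, which gives continuity. By construction $\phi_*z$ lies near $\phi_\epsilon(z)$, and $z=\psi_*\phi_*z$ lies near $\psi_\epsilon(\phi_*z)$. This bounds the Hausdorff distance.
\end{proof}

\begin{proposition}\label{prop:apartments}
The maps $\phi_*$ and $\psi_*$ send apartments to apartments.
\end{proposition}
\begin{proof}
Let $A$ be a twin apartment and put $z:=\phi_*A_\epsilon$. We first show that there is a constant $D$ such that
\begin{equation}\label{eq:local}
\text{for every $a\in z$ there is $y\in\Delta'_{-\epsilon}$ with $z\cap y^{\mathrm{op}}\subseteq B_D(a)$.}
\end{equation}
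Choose $x\in A_\epsilon$ with $\phi_\epsilon(x)$ close to $a$, let $\bar x$ be its opposite in $A$, and put $y:=\phi_{-\epsilon}(\bar x)$. Every $c\in z\cap y^{\mathrm{op}}$ is close to $\phi_\epsilon(x_1)$ for some $x_1\in A_\epsilon$. Since $\psi_+\times\psi_-$ maps $\Opp'$ close to $\Opp$, the number $\ell(\delta_*(\bar x,x_1))=d(x,x_1)$ is bounded. This proves \eqref{eq:local}.

Let $c\in z$ and $\rho>0$. Consider the finitely many reflections $\sigma=usu^{-1}$ with $s\in S'$ and $\ell(u)\leq\rho$. We have $\ell(w\sigma w^{-1})=d(w^{-1},\sigma w^{-1})$. Letting $w^{-1}$ tend to a point of $\partial\HH^n$ fixed by none of these reflections, we find $w\in W'$ with $\ell(w\sigma w^{-1})>2D$ for all of them. By Lemma~\ref{lem:cycles}(a) there is $a\in z$ with $\delta(a,c)=w$. On $B_\rho(c)$ the function $\delta(a,\cdot)$ takes values $wu$ with $\ell(u)\leq\rho$. So $m(a,P)>2D$ for every panel $P$ meeting $B_\rho(c)$.

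Choose $y$ as in \eqref{eq:local}. Some summand $\Sigma'$ in Lemma~\ref{lem:cycles}(b) contains $c$. By Lemma~\ref{lem:cycles}(c) and induction along minimal galleries, $\Sigma'\cap B_\rho(c)\subseteq z$. As $\rho$ is arbitrary and $\Delta'_\epsilon$ is locally finite, $z$ contains an apartment through $c$. Thus $z$ is a union of apartments.

By local finiteness, a limit of unions of apartments is a union of apartments. So Lemma~\ref{lem:apartments}(a) shows that $\phi_*\Sigma$ is a union of apartments for every apartment $\Sigma$, and it is non-empty as $\phi_*$ is injective. The same is true for $\psi_*$. Let $B\subseteq\phi_*\Sigma$ be an apartment. Then $\psi_*B$ is a non-empty union of apartments in a bounded neighbourhood of $\Sigma$. Hence $\psi_*B=\Sigma$, and $\phi_*\Sigma=B$.
\end{proof}

\subsection*{Roots}

A quasi-isometry $\chi:W\to W'$ is \emph{root-preserving} if there is a bijection $\chi_*:\Phi\to\Phi'$ such that $\chi(\alpha)$ is at finite Hausdorff distance from $\chi_*(\alpha)$ for every root $\alpha$. The rescaling argument in the next proof is the one used for pattern rigidity in \cite{Sc97, BM12}.

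\begin{lemma}\label{lem:pattern}
Let $\chi:W\to W'$ be root-preserving.
\begin{enumerate}[label=(\alph*)]
\item If $n\geq3$, then $\chi_*$ is induced by an isomorphism of the Coxeter buildings.
\item If $W=W'$ and $\chi$ has bounded displacement on some root, then $\chi_*$ is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n\geq3$. We claim that $\chi$ is at finite distance from an isometry of $\HH^n$. For non-uniform lattices this holds for every quasi-isometry, by the main theorem of \cite{Sc95}.

If $W$ and $W'$ are uniform, $\chi$ induces a quasiconformal homeomorphism $g$ of $\partial\HH^n$, which maps boundaries of walls to boundaries of walls. At almost every point $\xi$ it has an invertible derivative (see \cite{DK18} for the facts on quasiconformal maps used here). Fix two walls with disjoint boundaries, and translate them by $W$ close to points far out on a ray to $\xi$. Seen from such a point, one of the two translates stays a definite angle away from the backward direction. So there are boundaries of walls with radii $\rho_j\to0$ at distance $O(\rho_j)$ from $\xi$. Rescaling by $1/\rho_j$ shows that the derivative at $\xi$ maps a round hypersphere to a round hypersphere, so it is a similarity. Hence $g$ is $1$-quasiconformal, and thus a M\"obius transformation. This proves the claim.

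Comparing limit sets, we see that the isometry maps each half-space $\alpha$ to $\chi_*(\alpha)$. It therefore maps one tiling to the other, which proves (a). In (b) it fixes a disc of $\partial\HH^n$ pointwise, so it is trivial.

It remains to prove (b) for $n=2$. The homeomorphism $g$ of the circle induced by $\chi$ is the identity on an arc, so it preserves the orientation. Call a wall \emph{fixed} if $g$ fixes one of its endpoints. Since distinct walls share no endpoint, $g$ then fixes both. Suppose that $M$ is fixed and is crossed by a fixed wall. In each component of $\partial\HH^2\setminus\partial M$, the endpoints of the walls crossing $M$ form a discrete set which is ordered like $\ZZ$. The map $g$ preserves this ordered set and fixes one of its elements. So all walls crossing $M$ are fixed. A wall with an endpoint in the interior of the given arc is fixed, and so are the walls which cross it close to that endpoint. As the union of all walls is connected, all walls are fixed. Their endpoints are dense, so $g$ is the identity.
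\end{proof}

\begin{proposition}\label{prop:iso}
The map $\phi_\epsilon$ is at uniformly bounded distance from an isomorphism of buildings $f_\epsilon:\Delta_\epsilon\to\Delta'_\epsilon$.
\end{proposition}
\begin{proof}
For an apartment $\Sigma$ let $\chi_\Sigma:\Sigma\to\phi_*\Sigma$ be a quasi-isometry uniformly close to $\phi_\epsilon$. Let $\alpha$ be a root of $\Sigma$, and write $\alpha=\Sigma\cap\tilde\Sigma$ with $\tilde\Sigma$ adjacent to $\Sigma$. By linearity and Proposition~\ref{prop:apartments}, $\phi_*\Sigma$ and $\phi_*\tilde\Sigma$ are adjacent. By Lemma~\ref{lem:apartments}(c), applied in both buildings, $\beta:=\phi_*\Sigma\cap\phi_*\tilde\Sigma$ is a root at uniformly bounded Hausdorff distance from $\chi_\Sigma(\alpha)$. As the same holds for $\psi_\epsilon$, the map $\chi_\Sigma$ is root-preserving. Let $\iota:\Sigma\to\tilde\Sigma$ and $\iota':\phi_*\Sigma\to\phi_*\tilde\Sigma$ be the $\delta$-isometries fixing $\alpha$ and $\beta$ pointwise. By Lemma~\ref{lem:pattern}(b),
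\begin{equation}\label{eq:fold}
(\chi_{\tilde\Sigma})_*\circ\iota=\iota'\circ(\chi_\Sigma)_*\qquad\text{on the roots of }\Sigma .
\end{equation}

We claim that $(\chi_\Sigma)_*$ is induced by an isomorphism $f_\Sigma:\Sigma\to\phi_*\Sigma$. For $n\geq3$ this is Lemma~\ref{lem:pattern}(a). Let $n=2$. The three apartments $\Sigma$, $\tilde\Sigma$, $\Sigma+\tilde\Sigma$ are pairwise adjacent. The composition $\Sigma\to\tilde\Sigma\to\Sigma+\tilde\Sigma\to\Sigma$ of the maps $\iota$ interchanges the two chambers of $\Sigma$ in a panel on the wall of $\alpha$. So it is the reflection in that wall. By \eqref{eq:fold}, $(\chi_\Sigma)_*$ conjugates it to the reflection in the wall of $\beta$. Identifying $\Sigma$ with $W$ and $\phi_*\Sigma$ with $W'$, we conclude that $(\chi_\Sigma)_*$ is equivariant for an isomorphism $\theta:W\to W'$.

By the main theorem of \cite{CD00}, all Coxeter generating sets of a Coxeter group acting effectively, properly and cocompactly on a contractible manifold are conjugate. So $\theta(S)$ is conjugate to $S'$, and there is a $\theta$-equivariant isomorphism $f_\Sigma:\Sigma\to\phi_*\Sigma$. The boundary map of $f_\Sigma^{-1}\chi_\Sigma$ commutes with $W$. It therefore fixes the attracting fixed points of all hyperbolic elements, and so it is the identity. This proves the claim.

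Let $x\in\Sigma$. For each wall of the chamber $f_\Sigma(x)$, the chamber $\chi_\Sigma(x)$ is uniformly close to both roots bounded by that wall. So $w:=\delta(f_\Sigma(x),\chi_\Sigma(x))$ has $\ell(w^{-1}sw)$ uniformly bounded for all $s\in S'$. As $W'$ has trivial centre, this leaves only finitely many $w$. Hence $f_\Sigma$ is uniformly close to $\phi_\epsilon$.

An isomorphism of apartments is determined by its action on roots. So \eqref{eq:fold} gives $f_{\tilde\Sigma}\iota=\iota'f_\Sigma$. Thus $f_\Sigma$ and $f_{\tilde\Sigma}$ agree on $\alpha$ and induce the same bijection $S\to S'$. By Lemma~\ref{lem:apartments}(d), the maps $f_\Sigma$ for halves $\Sigma$ of twin apartments glue to a map $f_\epsilon$. Any two chambers lie in such a half, so $f_\epsilon$ transforms $\delta$ by a single isomorphism of Coxeter systems. The same construction for $\psi_\epsilon$ gives a map $g_\epsilon$. The composition $f_\epsilon g_\epsilon$ preserves $d$, and all balls of a given radius in $\Delta'_\epsilon$ have the same finite cardinality. So $f_\epsilon$ is surjective.
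\end{proof}

\section{Rigidity of the twinning}\label{sec:twinning}

The next result has no affine counterpart. Its proof uses that two distinct walls of $\HH^n$ stay close only in a set of directions of codimension at least two.

\begin{proposition}\label{prop:twinning}
Let $f_\epsilon:\Delta_\epsilon\to\Delta'_\epsilon$ be isomorphisms of buildings such that $(f_+\times f_-)(\Opp)$ is at finite Hausdorff distance $D$ from $\Opp'$. Then $(f_+,f_-)$ is an isomorphism of twin buildings.
\end{proposition}
\begin{proof}
Let $A$ be a twin apartment of $\Delta$ and put $B_\epsilon:=f_\epsilon(A_\epsilon)$. Transporting the opposition of $A$ gives mutually inverse isomorphisms between $B_+$ and $B_-$, which we denote by a bar. Since $h$ and $h'$ are the distances to $\Opp$ and $\Opp'$, we have $|h'(u,v)-d(u,\bar v)|\leq D$ for $u\in B_+$ and $v\in B_-$. Hence $B_\epsilon\cap v^{\mathrm{op}}\subseteq B_D(\bar v)$ for $v\in B_{-\epsilon}$. By Lemma~\ref{lem:cycles}(c), every panel $P$ meeting $B_\epsilon$ satisfies
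\begin{gather}
m(\bar v,P)\leq m(v,P)+2D,\label{eq:m}\\
m(\bar v,P)>2D\ \Longrightarrow\ \proj_Pv\in B_\epsilon .\label{eq:far}
\end{gather}

Fix $v\in B_-$. We call a panel $P$ meeting $B_+$ \emph{folded} if $\proj_Pv\notin B_+$. We will show that there is no folded panel.

\emph{Step 1: the limit points of folded panels.} By \eqref{eq:far}, folded panels lie on the finitely many walls $M$ of $B_+$ with $d(\bar v,\sigma_M\bar v)\leq2D$. For each such $M$ choose a gallery $(v=v_0,\dots,v_k)$ in $B_-$ which does not cross $\bar M$ and satisfies $d(\bar v_k,\sigma_M\bar v_k)>2D$. Let $\mathcal A$ be the finite set consisting of these walls $M$ and of all walls crossed by the galleries $(\bar v_0,\dots,\bar v_k)$.

Let $P$ be a folded panel on $M$ and let $u\in P\cap B_+$. By \eqref{eq:far} we have $\proj_Pv_k\in B_+$, so $\proj_Pv_i\neq\proj_Pv_{i+1}$ for some $i$. Let $Q$ be the panel containing $v_i$ and $v_{i+1}$, and let $M'\in\mathcal A\setminus\{M\}$ be the wall between $\bar v_i$ and $\bar v_{i+1}$. Lemma~\ref{lem:proj}(b) gives $m(u,Q)=1$. Now \eqref{eq:m}, with the signs exchanged, gives
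\[ d(u,\sigma_{M'}u)=m(\bar u,Q)\leq2D+1 . \]
So every limit point of folded panels in $\partial\HH^n=\partial B_+$ is fixed by the reflections in two distinct walls of $\mathcal A$. In other words, it lies outside
\[ \Omega:=\partial\HH^n\setminus\bigcup\nolimits_{M\neq M'\in\mathcal A}(\partial M\cap\partial M'). \]
If $n=2$, then $\Omega$ is the whole circle. If $n\geq3$, we have removed finitely many points and round spheres of codimension at least two. In both cases $\Omega$ is connected and dense.

\emph{Step 2: there is no folded panel.} Identify $B_+$ with $W'$ and put $\gamma(u):=\delta_*(v,u)u^{-1}$. If the panel containing $u$ and $us$ is folded, then $\delta_*(v,us)=\delta_*(v,u)$. Otherwise $\delta_*(v,us)=\delta_*(v,u)s$. So $\gamma$ changes exactly across the folded panels.

Suppose that $\gamma(u)=\gamma(u')$. Then $\delta_*(v,u)^{-1}\delta_*(v,u')$ has length $d(u,u')$. This element is the product of the types of the non-folded panels crossed by any minimal gallery from $u$ to $u'$. So such a gallery crosses no folded panel. Thus the fibres of $\gamma$ are convex. There are finitely many of them, and each is an intersection of half-spaces bounded by walls of $\mathcal A$.

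Assume that $\gamma$ is not constant. For a fibre $C$, let $\Lambda_C$ be the intersection of the closed discs at infinity of the half-spaces defining $C$. These finitely many closed sets cover $\partial\HH^n$, so some $\Lambda_C$ has an interior point. Its complement is open and non-empty. By Step 1 there is a point $\xi\in\Omega$ on the frontier of $\Lambda_C$. It lies on $\partial M$ for exactly one $M\in\mathcal A$, and near $\xi$ the polyhedron $C$ coincides with a half-space bounded by $M$. So all panels of $M$ near $\xi$ are folded. They accumulate at $\xi$, which contradicts Step 1.

\emph{Step 3: conclusion.} As $\gamma$ is constant, $v$ has exactly one opposite in $B_+$. The argument is symmetric in the signs, so $(B_+,B_-)$ is a twin apartment. Its opposition is an isomorphism $B_-\to B_+$ at distance at most $D$ from $v\mapsto\bar v$, so the two maps are equal. Thus $(f_+,f_-)$ commutes with the oppositions of the two twin apartments. As these preserve $\delta$, the maps $f_+$ and $f_-$ induce the same isomorphism $\theta$ of Coxeter systems. The formula $\delta_*(y,x)=\delta(\bar y,x)$ now shows that codistances in $A$ are transformed by $\theta$. Any two chambers lie in a twin apartment, and the claim follows.
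\end{proof}

\begin{theorem}\label{thm:main}
Every quasi-isometry $\Opp(\Delta)\to\Opp(\Delta')$ is at finite distance from the map induced by a unique isomorphism $\Delta\to\Delta'$. The distance is uniformly bounded.
\end{theorem}
\begin{proof}
The existence and the bound follow from Propositions~\ref{prop:split}, \ref{prop:iso} and \ref{prop:twinning}. For the uniqueness, let $g\in\Aut(\Delta)$ have bounded displacement on $\Opp$. As the sets $y^{\mathrm{op}}$ are unbounded, $g$ does not exchange the halves. So it has bounded displacement on each half. It therefore stabilizes every apartment and acts trivially on it.
\end{proof}

By Lemma~\ref{lem:undistorted}, this proves Theorem~\ref{thm:A}.

\section{Applications}\label{sec:applications}

We use the rigidity theorem of Tits (cf.\ \cite[Section 5.9]{AB08}): an automorphism of a thick twin building is trivial if it preserves signs and types, fixes two opposite chambers, and fixes all chambers adjacent to one of them. In particular, $\Aut(\Delta)$ acts on $\Opp$ with finite stabilizers. Since $G=G^\dagger H$, the group $\Gamma(G)$ is transitive on $\Opp$. So it has finite index in $\Aut(\Delta)$ and is quasi-isometric to $G$.

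The following lemma is well known for $2$-spherical types. We include a proof which covers all our cases.

\begin{lemma}\label{lem:rootgroups}
Let $(c_+,c_-)$ be the distinguished pair of opposite chambers and let $\alpha\in\Phi$. Consider the twin root $\hat\alpha:=\alpha c_+\cup(-\alpha)c_-$. Then $U_\alpha$ maps isomorphically onto the group of all sign- and type-preserving automorphisms which act trivially on every panel containing two chambers of $\hat\alpha$.
\end{lemma}
\begin{proof}
Let $P$ be a panel containing $wc_+\neq w'c_+$ with $w,w'\in\alpha$. One of the two roots separating $w$ and $w'$ forms a prenilpotent pair with $\alpha$. Call it $\beta$ and let $w\in\beta$. Then $P=\{wc_+\}\cup U_\beta w'c_+$. Every root in the open interval $(\alpha,\beta)$ contains $w$ and differs from $\beta$, so it contains $w'$. Hence $[U_\alpha,U_\beta]$ fixes $w'c_+$, and $U_\alpha$ acts trivially on $P$. The negative half is treated in the same way.

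Conversely, let $g$ be an automorphism as in the statement. Let $w\in-\alpha$ be adjacent to a chamber of $\alpha$. There is a unique $u\in U_\alpha$ such that $ug$ fixes $wc_+$. It also fixes $wc_-$, and hence all of $A(c_+,c_-)$. Moreover, it fixes all neighbours of any chamber of $\alpha c_+$ which is not adjacent to the wall. By the rigidity theorem $ug=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Theorem~\ref{thm:A} shows that (i) implies (ii). Given an isomorphism $\Delta\to\Delta'$, we compose it with an element of $\Gamma(G')$ so that it matches the distinguished pairs. By Lemma~\ref{lem:rootgroups} it then conjugates the root groups of $G$ onto those of $G'$, and (iii) follows. Finally, (iii) implies (i) because $G$ is quasi-isometric to $\Gamma(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Assertion (a) follows from Theorem~\ref{thm:main} and the remarks above.

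Let $\Lambda$ be a finitely generated group with a quasi-isometry $\chi:\Lambda\to\Opp$. Conjugating the left translations of $\Lambda$ by $\chi$ gives quasi-isometries of $\Opp$ with common constants. By Theorem~\ref{thm:main} each of them is uniformly close to a unique element $f_\lambda\in\Aut(\Delta)$, and by uniqueness $\lambda\mapsto f_\lambda$ is a homomorphism. The orbit map $\lambda\mapsto f_\lambda(\chi(1))$ is at bounded distance from $\chi$. So the kernel is finite and the image has finitely many orbits on $\Opp$. As the stabilizers in $\Aut(\Delta)$ are finite, the image has finite index. This proves (b).

An infinite simple group has neither non-trivial finite normal subgroups nor proper subgroups of finite index. So if $\Lambda$ and $\Gamma(G)$ are simple, then $\Lambda$ embeds in $\Aut(\Delta)$, and both groups are equal to their intersection. This proves (c).
\end{proof}

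\begin{proof}[Proof of Corollary~\ref{cor:D}]
By \cite{Bi25b} there are uncountably many RGD-systems of type $(4,4,4)$ over $\FF_2$ with pairwise different commutation relations. We replace each group $G$ by the image of $G^\dagger$ in $\Aut(\Delta)$. This does not change the commutation relations, and it makes $H$ finite by the rigidity theorem. The growth series of $W$ has denominator $1-t-t^2-t^3+t^4$, which has no zero with $|t|\leq1/2$. So \eqref{eq:lattice} holds, and all these groups are twin building lattices.

If two of them are quasi-isometric, then by the proof of Corollary~\ref{cor:B} their commutation relations agree up to a permutation of $S$ and an exchange of the signs. Hence each quasi-isometry class contains only finitely many of the systems.
\end{proof}

\end{document}
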